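\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\hx}{\widehat{x}}

\title[Connected sums of symplectic $4$-manifolds]{A Kneser--Milnor type theorem for connected sums of symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
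We construct an invariant of smooth 4-manifolds which is multiplicative under connected sums. It is nontrivial for closed symplectic 4-manifolds whose fundamental group is infinite and residually finite and whose universal cover has $b^+>0$. We use it to show that, for a connected sum of any number of minimal manifolds of this kind, every smooth connected sum decomposition is a regrouping of the given one on the level of fundamental groups, and every simply connected summand is a homotopy sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Bau04}, Bauer proved a connected sum formula for the Bauer--Furuta invariant \cite{BF04} and used it to restrict the ways in which a connected sum of closed 4-manifolds can be decomposed. Iida \cite{Iid21} carried the invariant, the formula and this application over to 4-manifolds with contact boundary. In both theories, a closed symplectic summand with $b_1=0$ contributes a multiple of the Hopf map $\eta$, which is nilpotent. Bauer's invariant of the canonical $\spinc$ structure vanishes as soon as there are five such summands, and Iida's as soon as there are four. In this paper we treat an unlimited number of summands, provided that they have infinite fundamental group and satisfy the following conditions.

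For an oriented 4-manifold $V$, possibly noncompact, we write $b^+(V)>0$ if some class in $H_2(V;\Z)$ has positive square. We call a closed connected symplectic 4-manifold $X$ \emph{admissible} if $b^+(X)>1$, the group $\pi_1(X)$ is infinite and residually finite, and the universal cover satisfies $b^+(\widetilde X)>0$. The last condition is automatic when $\pi_1(X)$ is a free group or an orientable surface group. For any other fixed group it holds once $b^+(X)$ is large enough (Lemma \ref{L2}).

\begin{thm}\label{invariant}
To each compact connected oriented smooth 4-manifold $Z$ one can assign a subset $\B(Z)\subset\spinc(Z)$, preserved by orientation-preserving diffeomorphisms, with the following properties.
\begin{enumerate}
\item $\B(Z_1\#Z_2)=\B(Z_1)\times\B(Z_2)$.
\item If $Z$ is closed, $\pi_1(Z)$ is finite and $b^+(Z)>0$, then $\B(Z)=\emptyset$.
\item If $Z$ is admissible, or is a weak symplectic filling with residually finite fundamental group, then $\B(Z)$ contains the canonical $\spinc$ structure.
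\end{enumerate}
\end{thm}

There is no bound on the number of summands and no congruence condition on $b^+$. The invariant gives exotic families in which connected sums factor uniquely.

\begin{thm}\label{monoid}
Let $G$ be an infinite, finitely presented, residually finite group. There are mutually homeomorphic minimal symplectic 4-manifolds $X^{(1)},X^{(2)},\dots$ with fundamental group $G$ such that
\[
X^{(i_1)}\#\cdots\#X^{(i_n)}\quad\text{and}\quad X^{(j_1)}\#\cdots\#X^{(j_k)}
\]
are diffeomorphic only if the two lists of indices agree up to order.
\end{thm}

Our main result concerns arbitrary decompositions. Nothing is assumed about the manifolds $M_j$ below.

\begin{thm}\label{main}
Let $X_1,\dots,X_n$ be admissible, and put $Z=X_1\#\cdots\#X_n$ and $G_i=\pi_1(X_i)$. Then every smoothly embedded 3-sphere in $Z$ separates. Moreover, for every smooth decomposition $Z=M_1\#\cdots\#M_k$ there is a partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_k$, with empty parts allowed, such that the following hold.
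\begin{enumerate}
\item The subgroup $\pi_1(M_j)\subset\pi_1(Z)$ is the free product of one conjugate of each $G_i$ with $i\in I_j$.
\item If $I_j=\emptyset$, then $M_j$ is simply connected and $b^+(M_j)=0$.
\item If $I_j=\emptyset$ and all the $X_i$ are minimal, then $M_j$ is a homotopy sphere.
\end{enumerate}
\end{thm}

\begin{cor}\label{unique}
Let $f\colon X_1\#\cdots\#X_n\to X_1'\#\cdots\#X_k'$ be a diffeomorphism between connected sums of admissible manifolds. Then $k=n$ and, after reordering, $f_*\pi_1(X_i)$ is conjugate to $\pi_1(X_i')$ for every $i$.
\end{cor}

The groups $G_i$ may themselves be free products, so these statements do not follow from Grushko's theorem. They fail for homeomorphisms.

\begin{ex}
Let $X$ be a closed symplectic 4-manifold with $\pi_1(X)=\Z$ and $b_2(X)-|\sigma(X)|\geq6$, and let $Z$ be the connected sum of $n$ copies of $X$. By \cite{HT97}, $Z$ is homeomorphic to the connected sum of $\#^n(S^1\times S^3)$ and a simply connected manifold. Hence homeomorphisms of $Z$ realize every automorphism of $H_1(Z)=\Z^n$. By Corollary \ref{unique}, a diffeomorphism acts on $H_1(Z)$ by a signed permutation matrix.
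\end{ex}

We also have a version with contact boundary. It is a counterpart, for any number of summands, of the restrictions on closed summands in \cite{Iid21}.

\begin{thm}\label{contact}
Let $X_1,\dots,X_n$ be admissible, and let $W_1,\dots,W_l$ be weak symplectic fillings with residually finite fundamental groups, where $l\geq 0$. Put
\[
Z=W_1\#\cdots\#W_l\#X_1\#\cdots\#X_n .
\]
If $Z=M\#N$ with $N$ closed and $b^+(N)>0$, then $\pi_1(N)$ contains a conjugate of some $\pi_1(X_i)$. In particular, a decomposition of $Z$ has at most $n$ closed summands with $b^+>0$.
\end{thm}

For $n=1$, Theorem \ref{main} is due to Kotschick--Morgan--Taubes \cite{KMT95} and Kotschick \cite{Kot97}, who need only $b^+>1$ and residual finiteness. Our use of finite symplectic covers comes from their argument. Ishida and Sasahara \cite{IS15} extended Bauer's non-vanishing theorem to certain summands with $b_1>0$, again for a bounded number of summands. Nakamura's $\mathrm{Pin}^-(2)$-monopole invariants \cite{Nak15} survive some arbitrarily long sums of special manifolds. For manifolds with boundary, the multiplicativity of skein lasagna modules was exploited by Ren and Willis \cite{RW24}. Invariants extracted from the Floer homology of hypersurfaces appear in \cite{Gad10} for open manifolds and in \cite{LLP23} for closed manifolds with $b_1>0$. For the failure of Kneser's splitting theorem in dimension four, see \cite{KLT95}.

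Our construction uses Heegaard Floer homology. A compact 4-manifold $K$ with connected boundary has relative invariants $x(K)$ in $HF^-(\partial K)$ and $\hx(K)$ in $\widehat{HF}(\partial K)$. The second one is multiplicative and takes values in a vector space, so it cannot be nilpotent. It is known to be nonzero for symplectic fillings \cite{OS04g}, and its non-vanishing is the hypothesis of the adjunction inequalities in \cite{HR23}. The main difficulty is to prove $\hx(K)\neq0$ for a compact piece $K$ of $\widetilde X$, whose boundary has no convexity. If $\hx(K)=0$, then the invariant of a boundary sum of $m$ copies of $K$ is divisible by $U^m$, while the order of $U$-torsion stays bounded as $m$ grows. On the other hand, finite covers of $X$ contain arbitrarily many copies of $K$ and have nonzero invariants. To prove Theorem \ref{main}(3), we apply the same argument to the difference of the invariants of two $\spinc$ structures.

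Two limitations should be stated. By Theorem \ref{invariant}(2), the method says nothing about sums of simply connected closed manifolds, such as five $K3$ surfaces. Also, Theorem \ref{main} does not identify the diffeomorphism types of the summands. We obtain that conclusion only within the families of Theorem \ref{monoid}.

Section \ref{settings} collects the facts that we use from Floer theory. In Section \ref{construction} we prove the non-vanishing result for covers and define $\B$. In Section \ref{properties} we prove the theorems stated above.

\section{Settings}\label{settings}

All manifolds are smooth and oriented, and embeddings of codimension zero preserve orientation. Floer homology is taken over $\F=\Z/2$. The canonical $\spinc$ structure of a symplectic manifold, and its pull-back to any cover, is denoted by $\fk$.

\subsection{Geometric settings}

A \emph{domain} is a compact connected 4-manifold with nonempty connected boundary. A \emph{2-handlebody} is a compact connected 4-manifold built from handles of index at most two; it is a domain. Boundary sum is written $\natural$.

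The following lemma serves only to show how common admissible manifolds are. We write $b_i^{(2)}$ for $L^2$-Betti numbers; see \cite{Luc02}.

\begin{lem}\label{L2}
Let $X$ be a closed connected 4-manifold with infinite fundamental group $G$. If
\[
1-b_1(X)+b^+(X)+b_1^{(2)}(G)>b_2^{(2)}(G),
\]
then $b^+(\widetilde X)>0$.
\end{lem}

\begin{proof}
Let $\mathcal H$ be the reduced second $L^2$-homology of $\widetilde X$. Its von Neumann dimension is $\chi(X)+2b_1^{(2)}(G)$. By Atiyah's $L^2$-signature theorem, the positive part $\mathcal H^+$ of the intersection form has dimension $\frac12(\chi(X)+\sigma(X))+b_1^{(2)}(G)$. This is the left-hand side of the inequality.

The 3-skeleton of a $K(G,1)$ is obtained from $X$ by attaching cells along generators of $\pi_2(X)=H_2(\widetilde X)$. Hence the closed span of the finite cycles has codimension $b_2^{(2)}(G)$ in $\mathcal H$, and it meets $\mathcal H^+$ nontrivially. Since the intersection form is continuous, some finite rational cycle has positive square.
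\end{proof}

For a nontrivial free group the inequality reads $b^+(X)>0$. For the fundamental group of a closed orientable surface of positive genus it reads $b^+(X)>1$.

\subsection{Relative invariants}

Let $K$ be a domain and $\s\in\spinc(K)$. Put
\[
\Gamma(K)=\operatorname{im}\bigl(\delta\colon H^1(\partial K;\Z)\to H^2(K,\partial K;\Z)\bigr),\qquad R(K)=\F[\Gamma(K)].
\]
Let $C^-(K,\s)$ be the Heegaard Floer complex $CF^-(\partial K,\s|_{\partial K})$ with twisted coefficients in $R(K)$ \cite[Section 8]{OS04p}. It is finitely generated and free over the Noetherian ring $R(K)[U]$. We write $H^-(K,\s)$ for its homology and $\widehat H(K,\s)$ for the homology of $C^-(K,\s)/U$. There is an exact sequence
\begin{equation}\label{exact}
H^-(K,\s)\xrightarrow{\ U\ }H^-(K,\s)\longrightarrow\widehat H(K,\s),
\end{equation}
compatible with cobordism maps. These groups depend on $\s$ only through $\s|_{\partial K}$. We call an element \emph{torsion} if a power of $U$ kills it.

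Removing a ball makes $K$ a cobordism from $S^3$ to $\partial K$. The twisted cobordism maps of \cite[Section 3]{OS06} send the generators for $S^3$ to classes
\[
x(K,\s)\in H^-(K,\s),\qquad \hx(K,\s)\in\widehat H(K,\s).
\]
They are defined up to the action of $\Gamma(K)$, and $\hx$ is the image of $x$ in \eqref{exact}. We write $\doteq$ for equality up to this action. (See \cite{JTZ21,JZ23} for naturality. The path joining the base points plays no role here, since any two choices are related by sliding the ball.) We use the following known facts.

\smallskip\noindent
(F1) \emph{Composition} \cite[Theorem 3.9]{OS06}. If $K\subset\Int L$ are domains and $\s\in\spinc(L)$, there is an $\F[U]$-linear map taking $x(K,\s|_K)$ to $x(L,\s)$, and a linear map taking $\hx(K,\s|_K)$ to $\hx(L,\s)$. If $\partial K=S^3$, these maps depend only on the restriction of $\s$ to the complement of $K$.

\smallskip\noindent
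(F2) \emph{Torsion.} If $b^+(K)>0$, then $x(K,\s)$ is torsion. For a disk bundle with positive Euler number, where $\Gamma=0$, this is \cite[Lemma 8.2]{OS06}. The general case follows by (F1).

\smallskip\noindent
(F3) \emph{Boundary sums.} For domains $L$ and $K$ we have $\Gamma(L\natural K)=\Gamma(L)\oplus\Gamma(K)$ and
\[
\widehat H(L\natural K,\ft\natural\s)=\widehat H(L,\ft)\otimes_\F\widehat H(K,\s).
\]
The cobordism $(\partial L\times[0,1])\natural K$ gives an $\F[U]$-linear map
\[
T_\s\colon H^-(L,\ft)\to H^-(L\natural K,\ft\natural\s).
\]
It depends on $\ft$ only through $\ft|_{\partial L}$, and $T_\s x(L,\ft)\doteq x(L\natural K,\ft\natural\s)$. Given a representative of $\hx(K,\s)$, we can normalize $T_\s$ so that the corresponding map on $\widehat H$ is $a\mapsto a\otimes\hx(K,\s)$. In particular
\begin{equation}\label{product}
\hx(L\natural K,\ft\natural\s)\doteq\hx(L,\ft)\otimes\hx(K,\s).
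\end{equation}
Indeed, form all Heegaard diagrams by connected sum at the base point, as in \cite[Proposition 6.1]{OS04p}. Disks and triangles which miss the base point are then products, so the hat complexes and the handle maps are tensor products.

Furthermore, the triangle count in the proof of \cite[Theorem 6.2]{OS04p}, taken with twisted coefficients, is an $R(L\natural K)[U]$-linear chain map
\begin{equation}\label{kunneth}
C^-(L,\ft)\otimes_{\F[U]}C^-(K,\s)\to C^-(L\natural K,\ft\natural\s)
\end{equation}
which is a quasi-isomorphism modulo $U$.

\smallskip
For a closed 4-manifold $X$ with $b^+(X)>1$, let $\Phi_{X,\ft}\in\F$ be the Ozsv\'ath--Szab\'o invariant without insertions. It vanishes unless $c_1(\ft)^2=2\chi(X)+3\sigma(X)$.

\smallskip\noindent
(F4) \emph{Gluing} \cite{JM08}. Let $L\subset X$ be a domain such that both $L$ and its complement have $b^+>0$, and let $\ft\in\spinc(X)$. Pairing with the relative invariant of the complement is an additive map $\lambda$ from the torsion submodule of $H^-(L,\ft|_L)$ to a group ring. Suppose that $\s\in\spinc(L)$ agrees with $\ft$ on $\partial L$. Then the coefficients of $\lambda(x(L,\s))$ are the numbers $\Phi_{X,\ft'}$, where $\ft'$ runs over the $\spinc$ structures equal to $\s$ on $L$ and to $\ft$ on the complement.

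\smallskip\noindent
(F5) \emph{Closed manifolds.} If $X$ is symplectic, then $\Phi_{X,\fk}=1$ \cite[Theorem 1.1]{OS04s}. If $\Phi_{X,\ft}\ne0$ and $\Sigma\subset X$ is a homologically nontrivial connected surface of genus $g\geq1$ with $\Sigma^2\geq0$, then $|c_1(\ft)\cdot\Sigma|+\Sigma^2\leq2g-2$ \cite[Theorem 1.5]{OS06}.

\subsection{A uniform bound on torsion}

By finite generation, a single power of $U$ kills all the torsion in $H^-(K,\s)$. This power does not grow under boundary sums.

\begin{lem}\label{exponent}
If $U^c$ kills the torsion in $H^-(L,\ft)$ and in $H^-(K,\s)$, then it kills the torsion in $H^-(L\natural K,\ft\natural\s)$.
\end{lem}

\begin{proof}
Put $A=R(L\natural K)[U]$. The homology of the cone of \eqref{kunneth} is a finitely generated $A$-module on which $U$ is invertible. It is therefore killed by an element of $1+UA$. Inverting $1+UA$ does not change torsion submodules, so \eqref{kunneth} induces an isomorphism on the torsion in homology.

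It remains to consider the tensor product. Localize $\F[U]$ at the ideal $(U)$, which again leaves the torsion unchanged. Let $H,H'$ be the homologies of the two factors and $P,P'$ their torsion submodules. Over this discrete valuation ring, $H/P$ and $H'/P'$ are flat, and the homology of the tensor product is isomorphic to
\[
(H\otimes H')\oplus\operatorname{Tor}(P,P').
\]
The second summand is killed by $U^c$. So are the images of $P\otimes H'$ and $H\otimes P'$ in the first, and the quotient by these images is the torsion-free module $H/P\otimes H'/P'$.
\end{proof}

\section{Construction}\label{construction}

\subsection{Domains which embed many times}

We say that a closed symplectic 4-manifold satisfies $(*)$ if its canonical class is Poincar\'e dual to an embedded symplectic surface, possibly empty or disconnected, with no spherical component. A minimal symplectic 4-manifold with $b^+>1$ satisfies $(*)$ by Taubes \cite{Tau96}, since a spherical component would have square $-1$. Taking preimages shows that $(*)$ passes to finite covers.

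\begin{prop}\label{copies}
Let $K$ and $D$ be domains with $b^+(D)>0$, and let $\s\in\spinc(K)$ and $\s_D\in\spinc(D)$. Suppose that for every $m$ there is a closed connected symplectic 4-manifold $Y_m$ containing one copy of $D$ and $m$ copies of $K$, all disjoint, such that their complement has $b^+>0$ and $\fk$ restricts on them to $\s_D$ and $\s$. Then the following hold.
\begin{enumerate}
\item $\hx(K,\s)\neq0$.
\item Suppose that every $Y_m$ satisfies $(*)$. If $E\in H_2(K;\Z)$ and
\[
\hx(K,\s+\PD(E))\doteq\hx(K,\s),
\]
then $E^2\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $m\geq1$ so that $U^m$ kills the torsion in $H^-(D,\s_D)$ and in $H^-(K,\s)$. Joining the given domains by tubes, we obtain
\[
L=D\natural K\natural\cdots\natural K\subset Y_m ,
\]
with $m$ copies of $K$. The complement of $L$ still has $b^+>0$. Let $\lambda$ be the map of (F4) for $\ft=\fk$. By (F5),
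\begin{equation}\label{nonzero}
\lambda\bigl(x(L,\fk|_L)\bigr)\neq0 .
\end{equation}
By Lemma \ref{exponent}, $U^m$ kills the torsion in $H^-(L,\fk|_L)$. If $U^my$ is torsion, then so is $y$. Hence
\begin{equation}\label{kill}
\text{a torsion element of $H^-(L,\fk|_L)$ which is divisible by $U^m$ is zero.}
\end{equation}

(1) Suppose that $\hx(K,\s)=0$. By (F3) and \eqref{exact}, each of the $m$ maps $T_\s$ which add a copy of $K$ has image divisible by $U$. Thus $x(L,\fk|_L)\doteq T_\s\cdots T_\s\,x(D,\s_D)$ is divisible by $U^m$. It is torsion by (F2), so it vanishes by \eqref{kill}. This contradicts \eqref{nonzero}.

(2) Put $\s'=\s+\PD(E)$, which agrees with $\s$ on $\partial K$. Choose representatives with $\hx(K,\s')=\hx(K,\s)$, and normalize $T_\s$ and $T_{\s'}$ accordingly at each of the $m$ steps. Then $T_\s+T_{\s'}$ has image divisible by $U$. As in (1), it follows that
\[
(T_\s+T_{\s'})\cdots(T_\s+T_{\s'})\,x(D,\s_D)=0 .
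\]
For $J\subset\{1,\dots,m\}$, let $\s_J\in\spinc(L)$ be obtained from $\fk|_L$ by replacing $\s$ with $\s'$ on the copies indexed by $J$. Expanding the product gives $\sum_Jx(L,\s_J)=0$ for suitable representatives. By \eqref{nonzero}, we have $\lambda(x(L,\s_J))\neq0$ for some $J\ne\emptyset$. So there is $\ft'\in\spinc(Y_m)$ with $\Phi_{Y_m,\ft'}\neq0$ which equals $\s_J$ on $L$ and $\fk$ on the complement.

The last condition gives $\ft'=\fk+\PD(C)$ with $C\in H_2(L;\Z)$. The class $C$ and the sum of the copies of $E$ indexed by $J$ have the same intersection number with every class in $H_2(L;\Z)$. Therefore $C^2=|J|\,E^2$.

Let $\kappa=\pm c_1(\fk)$ be the canonical class, and let $\Sigma$ be a component, of genus $g$, of the surface given by $(*)$. Then $\Sigma^2=\kappa\cdot\Sigma=g-1\geq0$, so (F5) gives $|c_1(\ft')\cdot\Sigma|\leq\kappa\cdot\Sigma$. Summing over the components, we get $|c_1(\ft')\cdot\kappa|\leq\kappa^2$. Since $c_1(\ft')^2=2\chi+3\sigma=\kappa^2$, we conclude that
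\[
4|J|\,E^2=\bigl(c_1(\ft')-c_1(\fk)\bigr)^2=2\kappa^2-2\,c_1(\ft')\cdot c_1(\fk)\geq0 .\qedhere
\]
\end{proof}

\begin{cor}\label{covers}
Let $V\to X$ be a connected regular cover with residually finite deck group $Q$, and let $K\subset V$ be a domain.
\begin{enumerate}
\item If $X$ is closed symplectic, $Q$ is infinite and $b^+(V)>0$, then $\hx(K,\fk|_K)\neq0$.
\item If in addition $X$ satisfies $(*)$, then $\hx(K,\fk|_K+\PD(E))\doteq\hx(K,\fk|_K)$ implies $E^2\geq0$.
\item If $X$ is the interior of a weak symplectic filling, then $\hx(K,\fk|_K)\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
If $P\subset V$ is compact, only finitely many $g\in Q\setminus\{1\}$ satisfy $gP\cap P\neq\emptyset$. Some normal subgroup $Q'$ of finite index avoids these elements, and then $P$ embeds in the finite cover $V/Q'$ of $X$.

For (1) and (2), let $D\subset V$ be a tubular neighborhood of a closed connected surface of positive square. Since $Q$ is infinite, we can find $m$ translates of $K$ and two translates of $D$ which are pairwise disjoint. Embed their union in a finite cover $Y_m$ and apply Proposition \ref{copies}.

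For (3), embed $K$ in a finite cover of the filling, which is again a weak filling. By Eliashberg \cite{Eli04}, this cover embeds symplectically in a closed symplectic manifold $Y$. His cap contains a symplectic surface $F$ of square zero, namely a closed-up page of an open book, and we may assume that $F$ has positive genus. Let $\Sigma_2$ be a closed surface of genus two. Define $Y_m$ as the symplectic sum \cite{Gom95} of $F\times\Sigma_2$ with $m$ copies of $Y$ along $m$ fibers $F\times\{\mathrm{pt}\}$. Two disjoint one-holed tori in $\Sigma_2$ which avoid these points give two disjoint domains with $b^+>0$, independent of $m$. Take one of them as $D$ and apply Proposition \ref{copies}.
\end{proof}

\subsection{Cutting along 3-spheres}

\begin{defn}
Let $V$ be a 4-manifold without boundary. A $\spinc$ structure $\s$ on $V$ is \emph{persistent} if $\hx(K,\s|_K)\neq0$ for every 2-handlebody $K\subset V$.
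\end{defn}

Persistence passes to open subsets. It is also unaffected by filling in punctures, since a 2-handlebody can be isotoped off a discrete set.

\begin{lem}\label{closed}
Let $N$ be a closed connected 4-manifold with $b^+(N)>0$. If $V$ contains the complement of finitely many open balls in $N$, then no $\spinc$ structure on $V$ is persistent.
\end{lem}

\begin{proof}
Let $K$ be the union of the handles of index at most two in a handle decomposition of $N$, chosen so that $K$ misses the balls. Then $b^+(K)>0$ and $\partial K=\#^r(S^1\times S^2)$. If $\s\in\spinc(V)$, then $\s|_K$ extends over $N$, so $\s|_{\partial K}$ has trivial first Chern class. In the standard Heegaard diagram for $\partial K$, the differential does not involve $U$. Hence
\[
H^-(K,\s|_K)=\widehat H(K,\s|_K)\otimes_\F\F[U]
\]
has no torsion. By (F2) we have $x(K,\s|_K)=0$, and so $\hx(K,\s|_K)=0$.
\end{proof}

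In the next two statements, $\mathcal S\subset V$ is a locally finite union of disjoint smoothly embedded 3-spheres.

\begin{lem}\label{position}
Let $K\subset V$ be a domain which is a 2-handlebody or is simply connected. After an isotopy, $K$ lies in the interior of a domain
\[
L=L_1\natural\cdots\natural L_p\natural\bigl(\natural^r\,S^1\times B^3\bigr)\subset V,
\]
where the $L_v$ are 2-handlebodies disjoint from $\mathcal S$.
\end{lem}

\begin{proof}
Choose a compact connected submanifold $P\subset V$ with $K\subset\Int P$, such that each sphere $S$ of $\mathcal S$ either misses $P$ or has a collar $S\times[-1,1]$ in $\Int P$. Removing the open collars leaves compact connected pieces $P_1,\dots,P_p$ with nonempty boundary. Give each $P_v$ a handle decomposition without 4-handles. Deleting neighborhoods of the cocores of the 3-handles leaves a 2-handlebody $L_v$.

Choose a 3-ball $B_S$ in each sphere $S\subset P$, and arrange that the cocores ending on $S\times\{\pm1\}$ end in $\Int B_S\times\{\pm1\}$. Then $(S\setminus\Int B_S)\times[-1,1]$ is a 1-handle attached to $\bigsqcup L_v$. The union $L$ of the $L_v$ and these 1-handles has the required form. It is the complement in $P$ of a regular neighborhood of a finite graph $\Lambda$. So it suffices to isotope $K$ off $\Lambda$ inside $P$.

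If $K$ is a 2-handlebody, this is possible by general position. If $K$ is simply connected, we move $\Lambda$ instead. First move the vertices out of $K$ and make the edges transverse to $\partial K$. Each arc of $\Lambda\cap K$ is then homotopic into $\partial K$ relative to its endpoints. In dimension four such homotopies can be replaced by isotopies.
\end{proof}

\begin{prop}\label{cutting}
A $\spinc$ structure is persistent on $V$ if and only if it is persistent on every component of $V\setminus\mathcal S$.
\end{prop}

\begin{proof}
One direction is clear. For the other, let $K\subset V$ be a 2-handlebody and take $L$ as in Lemma \ref{position}. The classes $\hx(L_v)$ are nonzero by assumption, and $\hx(S^1\times B^3)$ is the top generator of $\widehat{HF}(S^1\times S^2)$. By \eqref{product}, $\hx(L)$ is a tensor product of nonzero vectors over a field. Hence $\hx(L)\neq0$, and $\hx(K)\neq0$ by (F1).
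\end{proof}

\subsection{The invariant}

For a compact connected 4-manifold $Z$, let $\widetilde Z$ be the universal cover of its interior.

\begin{defn}
$\B(Z)$ is the set of $\spinc$ structures on $Z$ whose pull-back to $\widetilde Z$ is persistent.
\end{defn}

Let $H(Z)$ be the image of $H_2(\widetilde Z;\Z)$ in $H_2(Z;\Z)$, and put $H(Z)^*=\operatorname{Hom}(H(Z),\Z)$. We write $\overline\B(Z)\subset H(Z)^*$ for the set of restrictions of the classes $c_1(\s)$ with $\s\in\B(Z)$.

\begin{lem}\label{finite}
The set $\overline\B(Z)$ is finite.
\end{lem}

\begin{proof}
Represent finitely many generators of $H(Z)$ by closed connected surfaces embedded in $\widetilde Z$. It suffices to show that, for a disk bundle $K$ over a surface, only finitely many $\s$ satisfy $\hx(K,\s)\ne0$.

If the Euler number is zero, then $\s$ is determined by $\s|_{\partial K}$, and only finitely many $\spinc$ structures on $\partial K$ support $\widehat{HF}$. Otherwise $\Gamma(K)=0$, and $\hx(K,\s)$ lies in the finite-dimensional graded space $\widehat{HF}(\partial K)$. Its degree differs from $c_1(\s)^2/4$ by a constant, so it vanishes for all but finitely many $\s$.
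\end{proof}

\section{Properties}\label{properties}

\subsection{Non-vanishing and the connected sum formula}

\begin{proof}[Proof of Theorem \ref{invariant}]
Cut the universal cover of $Z_1\#Z_2$ along the lifts of the connected sum sphere. The components are punctured copies of $\widetilde Z_1$ and $\widetilde Z_2$, so (1) follows from Proposition \ref{cutting}. Statement (2) follows from Lemma \ref{closed}, since $b^+>0$ passes to finite covers. Statement (3) follows from parts (1) and (3) of Corollary \ref{covers}.
\end{proof}

We will need other regular covers as well. Let $Z$ be as in Theorem \ref{contact}, and put $\pi=\pi_1(Z)$ and $G_i=\pi_1(X_i)$. We also write $\fk$ for the connected sum of the canonical $\spinc$ structures. The group $\pi$ is residually finite, because it is a free product of residually finite groups \cite{Gru57}. For each $i$, fix a closed surface $\Sigma_i\subset\widetilde X_i$ of positive square, and consider the finite set
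\[
\Delta_i=\{g\in G_i\setminus\{1\}\mid g\Sigma_i\cap\Sigma_i\neq\emptyset\}.
\]
For a homomorphism $\rho$ defined on $\pi$, let $Z_\rho$ be the cover of $\Int Z$ with fundamental group $\ker\rho$.

\begin{prop}\label{rho}
Let $\rho$ be a homomorphism from $\pi$ to a residually finite group. Suppose that $\rho(G_i)$ is infinite and $\Delta_i\cap\ker\rho=\emptyset$ for every $i$. Then $\fk$ is persistent on $Z_\rho$.
\end{prop}

\begin{proof}
Cut $Z_\rho$ along the lifts of the connected sum spheres. Each component is a punctured regular cover of some $X_i$ or $\Int W_j$, with residually finite deck group. A cover of $X_i$ arising in this way is infinite. It has $b^+>0$, because $\Sigma_i$ embeds in it. Now apply Corollary \ref{covers} and Proposition \ref{cutting}.
\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem \ref{monoid}]
Gompf \cite{Gom95} realizes $G$ as the fundamental group of a symplectic sum $X$, along tori, of a product $\Sigma\times T^2$ with elliptic surfaces. We take $\Sigma$ of positive genus and take the elliptic surfaces to be $K3$ surfaces, using at least one. Then $\sigma(X)<0$. The complement of a fiber in a $K3$ surface contains a nucleus $C$ whose torus $T$ is a Lagrangian rim torus \cite{GM93,Gom95}. Thus $C\subset X$. Recall that $C$ and $C\setminus T$ are simply connected, that $b^+(C)=1$, and that $\partial C$ is a homology sphere.

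Let $X_g$ and $C_g$ be obtained by knot surgery along $T$ with a fibered knot of genus $g\geq1$ \cite{FS98}. The manifold $C_g$ is simply connected and has the intersection form of $C$. It is therefore homeomorphic to $C$ relative to the boundary \cite{Fre82,Boy86}, and $X_g$ is homeomorphic to $X$.

Since $T$ is Lagrangian and homologically essential, we can perturb the symplectic form so that $T$ becomes symplectic with either orientation \cite{Gom95}. This gives two symplectic forms on $X_g$, with canonical classes $\kappa_X\pm2g\PD[T]$. They are minimal by \cite{Ush06}. The manifold $X_g$ is admissible because $C_g$ lifts to its universal cover. Moreover $H_2(C_g;\Z)\subset H(X_g)$. By Theorem \ref{invariant}(3), the set $\overline\B(X_g)$ contains two distinct elements whose difference is divisible by $4g$.

For $Z$ with $\B(Z)\neq\emptyset$ and an integer $q\geq1$, put
\[
\beta_q(Z)=\frac{\#\{(b,b')\in\overline\B(Z)^2\mid b-b'\in qH(Z)^*\}}{\#\overline\B(Z)}\geq1 .
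\]
We have $H(Z_1\#Z_2)=H(Z_1)\oplus H(Z_2)$, so $\beta_q$ is multiplicative under connected sums by Theorem \ref{invariant}(1). By Lemma \ref{finite}, $\beta_q(X_g)=1$ for all large $q$, whereas $\beta_{4g}(X_g)>1$. Choose $g_1<g_2<\cdots$ so that $\beta_q(X_{g_i})=1$ whenever $q\geq4g_{i+1}$, and put $X^{(i)}=X_{g_i}$.

Suppose that two connected sums of these manifolds are diffeomorphic. The diffeomorphism preserves orientation, since both signatures are negative. If the multiplicities of the summands differ, let $i$ be the largest index at which they do. Then $\beta_{4g_i}$ takes different values on the two sums, a contradiction.
\end{proof}

\subsection{Connected sum decompositions}

A 3-sphere $S\subset Z$ gives a splitting $\pi=A*B$ if it separates, and $\pi=A*\Z$ otherwise. The \emph{vertex groups} are the conjugates of the fundamental groups of the components of $Z\setminus S$. An element which lies in no vertex group is called \emph{hyperbolic}. We use two elementary facts.

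First, a finitely generated subgroup without hyperbolic elements lies in a vertex group \cite{Ser80}. Second, $A$ and $B$ are residually finite, being subgroups of $\pi$. Given finitely many nontrivial elements of $\pi$, we can therefore replace $A$ or $B$, or both, by finite quotients so that these elements stay nontrivial and the hyperbolic ones among them still have infinite order. It suffices to keep the letters of their reduced and cyclically reduced words nontrivial.

\begin{proof}[Proof of Theorem \ref{contact}]
Put $A=\pi_1(M)$ and $B=\pi_1(N)$, and suppose that no $G_i$ is conjugate into $B$. Then each $G_i$ either is conjugate into $A$ or contains a hyperbolic element. Hence there is a finite quotient $\overline B$ of $B$ such that
\[
\rho\colon A*B\to A*\overline B
\]
satisfies the hypotheses of Proposition \ref{rho}. So $\fk$ is persistent on $Z_\rho$. But $Z_\rho$ contains the complement of finitely many balls in the $\overline B$-cover of $N$, which is closed and has $b^+>0$. This contradicts Lemma \ref{closed}.

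The last assertion follows because a nontrivial subgroup cannot be conjugate into two different factors of a free product.
\end{proof}

From now on $Z=X_1\#\cdots\#X_n$ is as in Theorem \ref{main}. The next proposition says that no 3-sphere can split one of the groups $G_i$.

\begin{prop}\label{elliptic}
For every smoothly embedded 3-sphere $S\subset Z$, each $G_i$ lies in a vertex group of the corresponding splitting.
\end{prop}

\begin{proof}
Suppose that $G_1$, say, contains a hyperbolic element $w$. Choose finite quotients so that $w$ has infinite order under
\[
\rho\colon\pi\to\overline A*\overline B,\qquad\text{respectively}\qquad\rho\colon\pi\to\overline A*\Z .
\]
Let $\rho_0$ be the composite of $\rho$ with the projection to the finite group $\overline A\times\overline B$, respectively $\overline A$. On every vertex group, $\rho$ and $\rho_0$ have the same kernel.

Choose a normal subgroup $G_1'\subset G_1$ of finite index which lies in $\ker\rho_0$ and misses $\Delta_1$. Consider
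\[
\varphi\colon\pi\to(G_1/G_1')*G_2*\cdots*G_n,\qquad\tau=(\rho,\varphi).
\]
The target of $\tau$ is residually finite, $\tau(w)$ has infinite order, $\ker\tau$ misses $\Delta_1$, and $\tau$ is injective on $G_2,\dots,G_n$. By Proposition \ref{rho}, $\fk$ is persistent on $Z_\tau$.

The kernel of $\varphi$ is normally generated by $G_1'$, so it lies in $\ker\rho_0$. For every vertex group $P$ it follows that $P\cap\ker\varphi\subset P\cap\ker\rho$, that is,
\[
P\cap\ker\varphi=P\cap\ker\tau .
\]
Thus the covering $Z_\tau\to Z_\varphi$ is trivial over each component of the complement of the preimage of $S$. These components therefore embed in $Z_\tau$, compatibly with $\fk$. Applying Proposition \ref{cutting} to the preimage of $S$, we find that $\fk$ is persistent on $Z_\varphi$.

However, $Z_\varphi$ contains the complement of finitely many balls in the finite cover of $X_1$ with fundamental group $G_1'$. This contradicts Lemma \ref{closed}.
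\end{proof}

\begin{prop}\label{minimal}
Suppose that all the $X_i$ are minimal and that $Z=M\#N$, where $N$ is simply connected and $b^+(N)=0$. Then $b_2(N)=0$.
\end{prop}

\begin{proof}
Let $N^\circ$ be $N$ minus an open ball. It lifts to a simply connected domain in $\widetilde Z$. Apply Lemma \ref{position} to the lifts of the spheres which separate the $X_i$. After an isotopy we have
\[
N^\circ\subset L=L_1\natural\cdots\natural L_p\natural\bigl(\natural^r\,S^1\times B^3\bigr),
\]
where each $L_v$ lies in a copy of some $\widetilde X_i$. Since $L$ is a 2-handlebody, Theorem \ref{invariant} gives $\hx(L,\fk)\neq0$. By (F1), $\hx(N^\circ,\fk)$ is then the generator of $\widehat{HF}(S^3)=\F$. It has degree zero, so the degree formula \cite{OS06} gives
\[
c_1(\fk|_{N^\circ})^2=-b_2(N).
\]

Define $E\in H_2(N^\circ;\Z)$ by $\PD(E)=-c_1(\fk|_{N^\circ})$. The structure $\fk+\PD(E)$ on $L$ is conjugate to $\fk$ on $N^\circ$ and equal to $\fk$ on the complement. By conjugation invariance \cite{OS06}, its relative invariant on $N^\circ$ is also the generator. Hence (F1) gives
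\[
\hx(L,\fk+\PD(E))\doteq\hx(L,\fk)\neq0 .
\]
Write $E=\sum_vE_v$ according to the orthogonal splitting $H_2(L;\Z)=\bigoplus_vH_2(L_v;\Z)$, and expand both sides by \eqref{product}. Two nonzero pure tensors over $\F=\Z/2$ are equal only if their factors are equal. Since $\Gamma(L)=\bigoplus_v\Gamma(L_v)$, we obtain
\[
\hx(L_v,\fk+\PD(E_v))\doteq\hx(L_v,\fk)\qquad\text{for every }v .
\]
Corollary \ref{covers}(2) now gives $E_v^2\geq0$. Therefore $-b_2(N)=E^2=\sum_vE_v^2\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A nonseparating 3-sphere would give a surjection $\pi\to\Z$ which kills all the vertex groups. By Proposition \ref{elliptic} it would kill every $G_i$, which is impossible because these groups generate $\pi$.

Now let $Z=M_1\#\cdots\#M_k$ and $B_j=\pi_1(M_j)$. Regard $\pi=B_1*\cdots*B_k$ as the fundamental group of a star of groups with trivial central group, and let $\mathcal T$ be the Bass--Serre tree. Its $k$ orbits of edges correspond to $k$ spheres in $Z$. If an element of $G_i$ acted hyperbolically on $\mathcal T$, its axis would contain an edge from one of these orbits. The element would then be hyperbolic for the corresponding sphere, contrary to Proposition \ref{elliptic}. Hence $G_i$ fixes a vertex $v_i$. Edge stabilizers are trivial, so each nontrivial element of $G_i$ fixes only $v_i$. Let $u_j$ be the vertex with stabilizer $B_j$, and let $I_j$ be the set of $i$ for which $v_i$ lies in the orbit of $u_j$. These sets partition $\{1,\dots,n\}$.

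Apply the Kurosh subgroup theorem \cite{Ser80} to $B_j\subset G_1*\cdots*G_n$. It expresses $B_j$ as the free product of a free group $F_j$ and of groups $B_j\cap gG_ig^{-1}$, one for each $i$ and each double coset $B_jgG_i$. Such an intersection is trivial unless $gv_i=u_j$, in which case it is all of $gG_ig^{-1}$. The latter happens for exactly one double coset if $i\in I_j$, and for none otherwise. Comparing first Betti numbers gives
\[
\sum_ib_1(G_i)=\sum_jb_1(B_j)=\sum_ib_1(G_i)+\sum_j\operatorname{rank}F_j .
\]
So every $F_j$ is trivial, which proves (1).

If $I_j=\emptyset$, then $M_j$ is simply connected by (1), and $b^+(M_j)=0$ by Theorem \ref{contact}. This proves (2). Statement (3) follows from Proposition \ref{minimal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Pull the second decomposition back by $f$ and apply Theorem \ref{main}. No $X_j'$ is simply connected, so all the $I_j$ are nonempty and $k\leq n$. By symmetry $k=n$, and each $I_j$ has exactly one element.
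\end{proof}

\end{document}
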